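\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theor}{Theorem}
\newtheorem{Corol}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{MotI}{Motivation I}
\newtheorem*{MotII}{Motivation II}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\CC{\mathbb C}\def\DD{\mathbb D}\def\HH{\mathbb H}\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}\def\BB{\mathbb B}
\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\la{\lambda}\def\Ga{\Gamma}\def\Si{\Sigma}\def\ve{\varepsilon}\def\bv{\mathbf v}
\def\im{\operatorname{Im}}

\begin{document}

\title[Stabilization of holomorphic tangencies]{Stabilization of holomorphic homoclinic tangencies in any dimension}
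\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{homoclinic tangency, Newhouse phenomenon, holomorphic family, parabolic implosion}

\begin{abstract}
We study holomorphic one-parameter families that unfold a homoclinic tangency of a saddle $P$. The dimension, the index of $P$, the order of contact and the speed of the unfolding are arbitrary. We assume that the tangency is in general position with respect to the strong invariant directions, and that the product of its two central multipliers does not have modulus one. We prove that the family itself contains open sets of maps with robust tangencies, associated to hyperbolic sets containing $P$.
\end{abstract}
\maketitle

\section{Introduction}

Newhouse \cite{N} discovered that a homoclinic tangency, which a small perturbation can destroy, generates tangencies that no small perturbation destroys. His proof rests on the thickness of Cantor sets in the line. For holomorphic maps the Cantor sets lie in the plane, where there is no order, and local perturbations are not available. This paper is about the \emph{generation of robust tangencies inside a given holomorphic family}. We start from two groups of results.

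\begin{MotI}[\cite{N,GTS,PV,Ro}]
In every dimension, a generic homoclinic tangency of a smooth diffeomorphism is accumulated by open sets of diffeomorphisms with robust tangencies. In the sectionally dissipative case, generic maps in these sets have infinitely many sinks.
\end{MotI}

\begin{MotII}[\cite{Bu,Bi1}]
There are polynomial automorphisms of $\CC^2$ of large degree, and of $\CC^3$ of low degree, with robust tangencies.
\end{MotII}

Motivation II consists of special examples, and the problem is to prove the holomorphic version of Motivation I. On complex surfaces, intersection criteria for sufficiently large Cantor sets are given in \cite{Bi2,AM,AMZ}. Avila, Lyubich and Zhang \cite{ALZ} have announced that every non-persistent \emph{quadratic} dissipative tangency on a \emph{surface} yields robust ones. We have not seen their proof, and we claim no priority for that case. Dujardin \cite{Du} showed that on surfaces degenerate tangencies yield quadratic ones, provided that the multipliers satisfy no persistent resonance. In dimension three or more we know of no general result.

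We solve the problem in every dimension and for every index, with no assumption on the order of contact or on resonances. Throughout, $f_\la\colon\Omega\to M$, $\la\in\DD$, is a holomorphic family of injective holomorphic maps, where $\Omega$ is an open subset of a complex manifold $M$.

\begin{definition}[Tangencies]
Let $P$ be a periodic saddle of $f_{\la_0}$. A \emph{homoclinic tangency} of $P$ is an isolated non-transverse intersection $q$ of two open discs of $W^u(P)$ and $W^s(P)$.
\begin{itemize}
\item Its \emph{order} is the intersection multiplicity. It is \emph{quadratic} if the order is two.
\item It is \emph{non-persistent} if, for $\la\ne\la_0$ near $\la_0$, all the intersections near $q$ of the continuations of the two discs are transverse.
\item Its \emph{loop} is the union of the orbits of $P$ and $q$.
\item A basic hyperbolic set $\Lambda$ of $f$ has a \emph{robust tangency} if, for every holomorphic map $\tilde f$ close to $f$ in the compact-open topology, some stable leaf of the continuation of $\Lambda$ is tangent to some unstable leaf.
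\item The tangency $q$ is \emph{stabilized in the family} if there are open sets $\cN\subset\DD$, arbitrarily close to $\la_0$, such that for $\la\in\cN$ the saddle $P_\la$ belongs to a basic set with a robust tangency.
\end{itemize}
\end{definition}

On surfaces our main result (Theorem~\ref{t.main} below) reads as follows.

\begin{Theor}\label{t.surface}
Suppose that $\dim M=2$ and that the product of the multipliers of $P$ does not have modulus one. Then every non-persistent homoclinic tangency of $P$ is stabilized in the family.
\end{Theor}

\subsection{Central multipliers and simple tangencies}
Let $s,u\ge1$ be the complex dimensions of $W^s(P)$ and $W^u(P)$. In higher dimension we use the customary general position assumptions, compare \cite{GTS}.

\begin{definition}[Simple tangencies]
The tangency $q$ is \emph{simple} if:
\begin{enumerate}
\item[\bf(S1)] its loop has a dominated splitting $E^{ss}\oplus E^c\oplus E^{uu}$ into complex bundles of dimensions $s-1$, $2$ and $u-1$, and
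\item[\bf(S2)] $q$ lies in neither of the strong manifolds $W^{ss}(P)$ and $W^{uu}(P)$.
\end{enumerate}
The multipliers $\mu$ and $\sigma$ of $P$ along $E^c$, with $|\mu|<1<|\sigma|$, are the \emph{central multipliers}.
\end{definition}

\begin{Theor}\label{t.main}
Suppose that $f_{\la_0}$ has a simple non-persistent homoclinic tangency of $P$ with $|\mu\sigma|\neq1$. Then there are open sets $\cN\subset\DD$, arbitrarily close to $\la_0$, such that:
\begin{enumerate}
\item[\bf(A)] for every $\la\in\cN$ the saddle $P_\la$ belongs to a basic set with a robust tangency, and
\item[\bf(B)] the parameters with a simple, quadratic, non-persistent tangency of $P_\la$ are dense in $\cN$.
\end{enumerate}
\end{Theor}

This gives a holomorphic form of the theorem of Palis and Viana.

\begin{Corol}\label{c.sinks}
If moreover $|\mu\sigma|<1$, then for $\la$ in a residual subset of $\cN$ the map $f_\la$ has infinitely many hyperbolic periodic orbits of stable dimension $s+1$. When $u=1$ these are sinks.
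\end{Corol}

We do not treat non-simple tangencies or the case $|\mu\sigma|=1$.

\section{Ingredients of the proofs}

\subsection{Saddle-nodes and covering properties}
Our plan comes from the stabilization of heterodimensional cycles by Bonatti, D\'iaz and Kiriki \cite{BDK}. They reduce the returns near a cycle to an iterated function system (IFS) in one central variable. There they find a saddle-node with a homoclinic return, and perturb it to a hyperbolic set with a covering property, a blender. They also keep track of the connections between this set and the initial saddles.

We follow the same three steps. Our central dynamics is the family $Q_c(x)=x^2+c$, as in \cite{PT}, and the saddle-node is that of $Q_{1/4}$. In one complex variable the pieces of the resulting IFS are disjoint, so they cover nothing. However, we can place them on a lattice of mesh $1/N$, with size about $1/(N\log^2N)$. For this we use Shishikura's secondary parabolic bifurcation \cite{S1}. The lattice is the rank two cusp that appears in McMullen's work \cite{Mc}.

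\subsection{Thin horseshoes meet fine lattices}
The substitute for the covering property is Proposition~\ref{p.net}. It says that the unstable leaves of a nonlinear horseshoe, however thin, meet the pieces of every such lattice. Applying it at each scale gives a recurrent set of configurations in the spirit of \cite{MY}, and hence a robust tangency. We work in a Banach space of graphs, so that we need no central manifold, linearization or invariant foliation.

\subsection{Reduction to quadratic tangencies}
Following Takens \cite{Ta} and Dujardin \cite{Du}, we compare the slopes with which the stable and unstable leaves accumulate on a tangency. We compute these slopes along orbits that go twice around the loop. This is why no non-resonance condition is needed.

\subsection{Organization of the paper}
Section~\ref{s.simple} contains the reduction to quadratic tangencies and the study of the return maps. Nonlinear horseshoes are treated in Section~\ref{s.nonlinear} and the lattices in Section~\ref{s.lattice}. Theorem~\ref{t.main} is proved in Section~\ref{s.stab}, and its consequences in Section~\ref{s.end}.

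Passing to $f_\la^{-1}$ if necessary, we assume that $|\mu\sigma|<1$. We fix a neighborhood $\cU$ of the loop so small that, for $\la$ near $\la_0$, the splitting in (S1) extends to the maximal invariant set of $\cU$. All the orbits we construct stay in $\cU$, so (S1) holds for all the new tangencies. We write $\DD_r=\{|x|<r\}$.

\section{Simple tangencies and their return maps}\label{s.simple}

\subsection{Local and global maps}
To lighten the notation let $P$ be fixed; otherwise use its period map near $P$. Take coordinates $(X,Y)\in\CC^u\times\CC^s$, holomorphic in $\la$, with $W^u_{\rm loc}=\{Y=0\}$ and $W^s_{\rm loc}=\{X=0\}$. For small $Y$ and $\bar X$ there is a unique local orbit segment $(X_j,Y_j)_{0\le j\le n}$ with $Y_0=Y$ and $X_n=\bar X$. Write $X_0=A_n(Y,\bar X)$ and $Y_n=B_n(Y,\bar X)$.

\begin{lemma}\label{l.local}
There are holomorphic functions $\phi^u,\phi^s$ and nowhere zero holomorphic vector functions $e^u,e^s$ such that, uniformly in all variables and in $\la$,
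\[
A_n=\sigma^{-n}\big(\phi^u(\bar X)\,e^u(Y)+o(1)\big),\qquad
B_n=\mu^n\big(\phi^s(Y)\,e^s(\bar X)+o(1)\big).
\]
\end{lemma}

\begin{proof}
Write $Y_{j+1}=\mathsf M(X_j,Y_j)Y_j$ with a holomorphic matrix $\mathsf M$. For some $\theta<1$ we have $\mathsf M(X_j,Y_j)-\mathsf M(0)=O(\theta^j+\theta^{n-j})$. By (S1), $\mu^{-k}\mathsf M(0)^k$ tends to a projection of rank one.

Split the product of the $n$ matrices $\mu^{-1}\mathsf M(X_j,Y_j)$ into the first $m$ factors, the last $m$ factors and the rest. As $n\to\infty$, the first block tends to a function of $Y$ and the last to a function of $\bar X$. The middle block is within $O(\theta^m)+o(1)$ of the projection. Letting $m\to\infty$ gives the formula for $B_n$. At the origin the limit is the projection, so $e^s\neq0$ nearby. For $A_n$ use $f^{-1}$.
\end{proof}

In particular, if a $u$-disc crosses $W^s_{\rm loc}$ transversely at $(0,Y_0)$, then its $n$-th iterate contains the graph of a function
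\begin{equation}\label{e.incl}
\mu^n\big(\phi^s(Y_0)\,e^s+o(1)\big).
\end{equation}
The symmetric statement holds for $s$-discs. Also, $\phi^s$ is a submersion with $\phi^s\circ f=\mu\phi^s$, so its level sets are the strong stable leaves. Likewise, those of $\phi^u$ are the strong unstable leaves.

Choose points $q^-\in W^u_{\rm loc}$ and $q^+=(0,Y^+)$ in the orbit of $q$. Let $G=(G^u,G^s)$ be the iterate of $f_\la$ that, for $\la=\la_0$, takes $q^-$ to $q^+$. By (S1), $TW^u$ and $TW^s$ are the sums of $E^{uu}$ and $E^{ss}$, respectively, with one and the same line of $E^c$. Hence there are coordinates $\bar X=(t,Z)\in\CC\times\CC^{u-1}$ centered at $q^-$, and linear coordinates $X=(X_1,X_2)$, such that $G^u_2(t,Z,0)=Z$ and $G_1^u(\cdot,\cdot,0)$ is critical at $0$ for $\la=\la_0$. Put $\bv=\partial_tG^s(0)$. At $\la_0$,
\begin{equation}\label{e.nonzero}
\phi^u(0),\quad \phi^s(Y^+),\quad \partial_t\phi^u(0),\quad d\phi^s_{Y^+}(\bv),\quad e^u_1(Y^+),\quad \partial_YG_1^u(0)\,e^s(0)\quad\text{are not zero.}
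\end{equation}
The first two conditions are (S2). The next two hold because the common tangent line lies in $E^c$. For the last two, Lemma~\ref{l.local} and domination give $TW^s\oplus\CC e^u=E^{ss}\oplus E^c$ and $TW^u\oplus\CC e^s=E^c\oplus E^{uu}$. The form $dX_1$ vanishes on $TW^s+TW^u\supset E^{ss}\oplus E^{uu}$, so it cannot vanish on either of these two spaces.

\subsection{Lowering the order}

\begin{proposition}\label{p.quadratic}
There are parameters arbitrarily close to $\la_0$ with a simple, quadratic, non-persistent tangency of $P$.
\end{proposition}

\begin{proof}
Consider the simple non-persistent tangencies of $P$ with loop in $\cU$ and parameter in a given small disc around $\la_0$. Take one of least order $d$, and rename it $(q,\la_0)$. Suppose that $d\ge3$.

Let $Y=\Ga(t,Z)$ and $X=\Si(Y)$ be small graphs near $q^-$ and $q^+$. Eliminating $Z$, the equations for $G(\Ga)\cap\Si$ reduce to one equation $g(t;\la,\Ga,\Si)=0$. Choose $t$ so that $g(t;\la_0,0,0)=t^d$ and the $d$ small zeros of $g(\cdot;\la,0,0)$ have sum zero. Let $g^s(t)$ and $g^u(t)$ be the derivatives of $g$ at $(\la_0,0,0)$ in the directions $\Ga=e^s$ and $\Si=e^u$. By \eqref{e.nonzero} they do not vanish at $0$.

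Translate the Weierstrass polynomial of $g$ to the form $t^d+\sum_{i\le d-2}p_it^i$. Write $p=(p_i)$, $p^*(\la)=p(\la,0,0)$, and let $\Delta$ be the discriminant. Non-persistence means that $\Delta(\cdot,0,0)\not\equiv0$.

\smallskip\noindent\emph{Leaves that have gone once around the loop.}
Suppose that $p^*(\la)=O(|\mu/\sigma|^{j/2})$ with $j$ large. For $\bar X$ near $0$, Lemma~\ref{l.local} shows that $g(t;\la,0,A_j(\cdot,\bar X))=0$ has a simple root, holomorphic in $(\la,\bar X)$, with
\begin{equation}\label{e.root}
t^d=-\sigma^{-j}g^u(0)\,\phi^u(\bar X)\,(1+o(1)).
\end{equation}
So $f^jG(W^u_{\rm loc})$ contains a graph $\Ga_j=\mu^j(\phi^s(Y^+)e^s+o(1))$ near $q^-$. At $\la_0$ the zeros of $g(\cdot;\la_0,\Ga_j,0)$ are simple. This gives a transverse homoclinic orbit that leaves $W^u_{\rm loc}$ near $q^-$ and enters $W^s_{\rm loc}$ near $q^+$.

\smallskip\noindent\emph{The slopes agree.} We claim that
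\begin{equation}\label{e.slope}
(g^s/g^u)'(0)=0.
\end{equation}
By \eqref{e.incl}, the transverse orbit provides graphs $\Ga=\mu^n(ke^s+o(1))$ in $W^u(P)$, with $k\ne0$. By Hurwitz's theorem $\Delta(\cdot,\Ga,0)$ has an isolated zero $\la_n\to\la_0$. The corresponding tangency is simple and non-persistent, so its order is $d$. Hence $p(\la_n,\Ga,0)=0$, that is,
\[
p^*(\la_n)=-\mu^n\big(k[g^s]+o(1)\big),
\]
where $[\,\cdot\,]$ denotes the Taylor polynomial of degree $d-2$. Thus the limit direction of the holomorphic curve $p^*$ at $\la_0$ is $[g^s]$. Using stable leaves, it is also $[g^u]$. Since $d\geq3$, this proves \eqref{e.slope}. The argument applies to every tangency of least order, with any scalar equation for it.

\smallskip\noindent\emph{A tangency whose slopes differ.}
Take a circle around $\la_0$ on which $\|p^*\|\asymp|\mu/\sigma|^{j/2}$. Since $g^s(0)\ne0$, we have $p^*=O(p_0^*)$. So on this circle $\Delta(\la,\Ga_j,0)$ is a constant multiple of $(p_0^*)^{d-1}(1+o(1))$. It therefore has an isolated zero $\la_j$ inside the circle. This gives a simple non-persistent tangency, necessarily of order $d$, at some $t_j\to0$. Its global map is $Gf^jG$.

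Move $W^u_{\rm loc}$ in the direction $e^s$. The root \eqref{e.root} moves with velocity $-(g^s(0)+o(1))/(d\,t^{d-1})$, which is large. So the point $G^s$ moves with $\bv+o(1)$ times this velocity. By Lemma~\ref{l.local} and \eqref{e.nonzero}, the velocity of $\Ga_j$ is a nonzero constant times $(\phi^u)^{(1-d)/d}e^s+o(1)$. For the new tangency, the ratio in \eqref{e.slope} is thus a constant times
\[
\phi^u(t,0)^{(1-d)/d}\,g^s(t)/g^u(t)+o(1).
\]
Its derivative vanishes at $t_j$. Letting $j\to\infty$ and using \eqref{e.slope}, we get $\partial_t\phi^u(0)=0$. This contradicts \eqref{e.nonzero}.
\end{proof}

\subsection{Central dynamics}
From now on the tangency is quadratic. After the Morse lemma and a change $X_1\mapsto X_1-g_\la(X_2)$ with $g_\la(0)=0$, we have $G^u(t,Z,0)=(t^2+\eta(\la),Z)$. Here $\eta(\la_0)=0$ and $\eta\not\equiv0$.

We give the point $(A_n(Y,t,Z),Y)$ the coordinates $(t,Z,Y)$. The return map $R_n=G\circ f^n$ takes $(t,Z,Y)$ to $(t',Z',Y')$ exactly when
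\begin{equation}\label{e.system}
G^u(t,Z,B_n)=A_n(Y',t',Z'),\qquad Y'=G^s(t,Z,B_n),\qquad B_n=B_n(Y,t,Z).
\end{equation}
Let $\ell$ be the multiple of $d\phi^s_{Y^+}$ with $\ell(\bv)=1$.

\begin{lemma}\label{l.return}
There are $a=k_1\sigma^{-n}$ and $b=k_2(\mu\sigma)^n$, with constants $k_1,k_2\ne0$, and a holomorphic function $c=c_n(\la)$ with the following properties. For large $n$, $c_n$ maps the \emph{window} $\{|c_n|<2\}$ properly onto $\DD_2$, and the window is exponentially close to $\la_0$. For $\la$ in the window, after a translation of the coordinates, \eqref{e.system} reads
\begin{equation}\label{e.R}
t^2+a^2c+ab\,\ell(Y)=at'+F_1,\qquad Z=F_2,\qquad Y'=t\bv+F_3.
\end{equation}
The $F_i$ are functions of $(t,t',Z',Y)$ that vanish at $0$. Where these variables are at most $|a|^{1/3}$, their derivatives satisfy
\[
\begin{array}{c|cccc}
&\partial_t&\partial_{t'}&\partial_{Z'}&\partial_Y\\ \hline
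F_1&o(a)&o(a)&O(a)&o(ab)\\
F_2&O(a)&O(a)&O(a)&O(ab)\\
F_3&o(1)&O(a)&O(a)&O(ab)
\end{array}
\]
\end{lemma}

\begin{proof}
Solve all the equations in \eqref{e.system}, except the $X_1$-equation, for $(Z,Y')$. This gives $Z=O(\sigma^{-n})$ and $Y'=G^s(t,0,0)+O(\sigma^{-n})$ on a fixed domain, and $Y$ enters only through $B_n=O(\mu^n)$. Cauchy's estimates give the last two rows.

The remaining equation has the form $t^2+\eta=F(t,t',Z',Y)$. By Lemma~\ref{l.local} and \eqref{e.nonzero}, at points and parameters tending to those of the tangency,
\[
\partial_{t'}F=\sigma^{-n}(k_1+o(1)),\quad \partial_tF=\sigma^{-n}(k_0+o(1)),\quad \partial_YF=-\mu^n(k_1k_2\ell+o(1))
\]
with $k_1,k_2\neq0$, and $\partial_{Z'}F=O(\sigma^{-n})$. Move the origin of $t$ to $k_0\sigma^{-n}/2$, which removes the term $k_0$. Move the origin of $(Z,Y)$ to the solution of the other equations with $t'=t=k_0\sigma^{-n}/2$ and $(Z',Y')=(Z,Y)$. The constant left in the first equation is
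\begin{equation}\label{e.c}
a^2c_n(\la)=\eta(\la)-\sigma^{-n}\big(\phi^u(0)e_1^u(Y^+)+o(1)\big).
\end{equation}
On a fixed disc around $\la_0$ it equals $\eta+O(\sigma^{-n})$. The claims about the window follow from Rouch\'e's theorem.
\end{proof}

\begin{remark}\label{r.subst}
Replace $B_n$ in \eqref{e.system} by a function $\Ga(t,Z)=O(a^2)$ defined on a fixed neighborhood of $0$. The system then describes $G(\Ga)$ in the coordinates $(t',Z',Y')$. It becomes \eqref{e.R} with $Y=0$, plus terms that are $O(|ab|+\|\Ga\|)$ together with their derivatives. The term added to $t^2+a^2c$ is $\partial_YG_1^u(0)\Ga(0)+O(ab)+o(\|\Ga\|)$.
\end{remark}

Put $t=ax$, $Z=a^{3/2}z$ and $Y=ay$. On bounded sets, \eqref{e.R} determines $(x',z,y')$ as a function of $(x,z',y)$, with
\begin{equation}\label{e.cross}
(x',z,y')=(Q_c(x),0,x\bv)+o(1),\qquad \partial_y(x',z,y')=b\big((\ell,0,0)+o(1)\big).
\end{equation}

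\subsection{From the IFS to horseshoes}
Fix a large constant $K$. Let $\BB^u\subset\CC^{u-1}$ be the unit ball and $\BB^s\subset\CC^s$ the ball of radius $3K\|\bv\|$. Let $V\Subset\DD_3$ be a Jordan domain. A \emph{horizontal graph} over $V$ is a holomorphic map $\Ga\colon V\times\BB^u\to\BB^s$. A \emph{vertical graph} is a holomorphic map $\Si\colon\BB^s\to V\times\BB^u$. If one of the two has relatively compact range, they meet transversely at a single point, by the Schwarz lemma.

A \emph{branch} is a univalent branch $\psi$ of $Q_c^{-k}$, $k\geq1$, defined near $\overline V$. Let $c_n(\la)\to c$. By \eqref{e.cross}, along $\psi$ the map $R_n^k$ determines $(x,z,y')$ as a function of $(x',z',y)$, and this function tends to $\big(\psi(x'),0,Q_c^{k-1}(\psi(x'))\,\bv\big)$. So for large $n$ there is a forward transform $T_\psi$, which takes horizontal graphs over a neighborhood of $\psi(\overline V)$ to horizontal graphs over $V$. There is also a backward transform $S_\psi$ of vertical graphs.

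A \emph{Markov system} is a finite family of at least two branches such that the sets $\psi(\overline V)$ are disjoint and contained in $V$. By the usual graph transform argument it defines a horseshoe for large $n$. The local unstable and stable leaves are the limits of the compositions $T_{\psi_1}T_{\psi_2}\cdots$ and $S_{\psi_1}S_{\psi_2}\cdots$.

\begin{proposition}\label{p.link}
For large $n$, the horseshoe of a Markov system is homoclinically related to $P$.
\end{proposition}

\begin{proof}
We find a vertical graph in $W^s(P)$ and a horizontal one in $W^u(P)$. We may pass to subsequences. Constants $C$ do not depend on $K$. We apply Rouch\'e's theorem on the circle $|t-\tau|=|\tau|/10$, where $|t^2-\tau^2|\ge0.19|\tau|^2$.

\smallskip\noindent\emph{The stable manifold.}
For $|\tau|\ge K|a|$, an \emph{$s$-disc of size $\tau$} is a graph $(t,Z)$ over $\|Y\|<4\|\bv\||\tau|$ with $|t-\tau|\le|\tau|/10$ and $\|Z\|\le|\tau|/K$. By \eqref{e.c} we have $|\eta|\asymp|a|$. Replacing $A_n$ by $0$ in \eqref{e.system}, we see that $R_n^{-1}(W^s_{\rm loc})$ contains an $s$-disc of size $\sqrt{-\eta}$.

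Take an $s$-disc of size $\tau'$, and let $\tau^2=a\tau'$ with $|\tau|\ge K|a|$. For $|t|\le2|\tau|$ and $\|Y\|<4\|\bv\||\tau|$, the third equation of \eqref{e.R} has a unique solution on that disc, because $F_3=o(\tau)$ and $|\tau'|\ge K|\tau|$. The first equation then says that $t^2-\tau^2$ equals a function bounded by $(1/10+C/K+o(1))|\tau|^2$. The second gives $Z=O(\tau^2)$. So the preimage contains $s$-discs of sizes $\pm\tau$.

Repeat this until $K\le|\tau/a|<K^2$. By \eqref{e.cross}, the last two discs tend to constant graphs $(x_\pm,0)$. The points $x_\pm$ are distinct and large, and the ratio of their moduli is between $1/2$ and $2$. So one of them is not postcritical for $Q_c$. Its preimages accumulate on the Julia set, which meets $V$. Pulling back gives a vertical graph over $V$.

\smallskip\noindent\emph{The unstable manifold.}
For $K|a|\le|\tau|\le|a|^{1/2}$, a \emph{$u$-disc of size $\tau$} is a graph $Y$ over $|t|,\|Z\|<4|\tau|$ with $\|Y\|\le2\|\bv\||\tau|$ and $|\ell(Y)-\tau|\le|\tau|/8$. Put $\tau_1^2=-ab\tau$, so that $\tau_1=o(\tau)$.

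Suppose that $|\tau_1|\ge K|a|$, and let $|t|,|t'|,\|Z'\|<4|\tau_1|$. Solve the second equation of \eqref{e.R} for $Z$. The first equation then says that $t^2-\tau_1^2$ equals a function bounded by $(1/8+C/K+o(1))|\tau_1|^2$. The third gives $Y'=t\bv+o(\tau_1)$. So the image contains a $u$-disc of size $\tau_1$.

Suppose instead that $|\tau_1|<K|a|$. For $|x|\le2K$, the image is then given by
\begin{equation}\label{e.last}
x'=x^2+c+d_n+o(1),\qquad y'=x\bv+o(1),
\end{equation}
with a constant $|d_n|\le2K^2$.

By Remark~\ref{r.subst} with $\Ga=0$, the same alternative holds for $G(W^u_{\rm loc})$, with some $\tau_1^2=O(ab)$. After finitely many steps we thus find a piece \eqref{e.last} in $W^u(P)$. Let $d_n\to d_\infty$. Some $\psi(\overline V)$ does not contain $c+d_\infty$. Near this set, \eqref{e.last} contains a horizontal graph, and we apply $T_\psi$ to it.
\end{proof}

\section{Nonlinear horseshoes}\label{s.nonlinear}

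Consider a Markov system $\{\psi_0,\psi_1\}$ over $V$. Let $\cG$ be the open ball of radius $3K\|\bv\|$ in the Banach space of bounded holomorphic maps $V\times\BB^u\to\CC^s$. The transforms $T_0,T_1\colon\cG\to\frac12\cG$ are holomorphic contractions. Let $\Ga_0$ be the fixed point of $T_0$. For a word $w=i_1\cdots i_m$ put $T_w=T_{i_1}\circ\cdots\circ T_{i_m}$. Norms of functions on $\cG$ are supremum norms.

\begin{definition}\label{d.nonlinear}
The pair $(T_0,T_1)$ is \emph{nonlinear} if the following conditions hold.
\begin{enumerate}
\item[\bf(N1)] Uniformly on $\cG$, $T_0^m\Ga=\Ga_0+\mu_0^m\Phi(\Ga)e+O(|\mu_0\theta|^m)$. Here $0<|\mu_0|<\theta<1$, $e$ is a vector, and $\Phi$ is a bounded holomorphic function with $\Phi(\Ga_0)=0$ and $D\Phi(\Ga_0)e=1$.
\item[\bf(N2)] $\Phi(T_1\Ga_0)\ne0$ and $\kappa(1)\neq0$, where $\kappa(w)=D(\Phi\circ T_w)(\Ga_0)e$.
\item[\bf(N3)] $\kappa(10^m1)=\mu_0^m\kappa(1)^2(1+\beta\nu^m+o(\nu^m))$, with $\beta\ne0$ and $\nu\in\DD\setminus\RR$.
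\end{enumerate}
We then put $\gamma=|\mu_0|/(32\|\Phi\|)$, and denote by $\cV$ the set of holomorphic functions $v\colon\cG\to\DD$ with $|Dv(\Ga_0)e|\ge\gamma$.
\end{definition}

\begin{proposition}[Generation of nonlinear pairs]\label{p.prep}
Arbitrarily close to $\la_0$ there is a parameter $\la_1$ with a nonlinear pair whose horseshoe $\Lambda'$ is homoclinically related to $P$. The saddle $P'\in\Lambda'$ with itinerary $0^\infty$ has a simple, quadratic, non-persistent tangency. Its central multipliers are $\mu_0$ and some $\sigma_0$ with $|\mu_0\sigma_0^2|<1$.
\end{proposition}

\begin{proposition}[Intersection with lattices]\label{p.net}
Consider a nonlinear pair and a compact family $\cL$ of lattices of $\CC$. For every large $N$ there is a finite set of nonempty words with the following property. Let $v\in\cV$, $L\in\cL$, $\omega_0\in\CC$ and $\rho\in\CC$ with $(\log N)^{-3}\le N|\rho|\le1$. Then there are a word $w$ in the set and $\omega\in\omega_0+L/N$ such that $\hat v=(v\circ T_w-\omega)/\rho$ satisfies
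\[
\|\hat v\|\le1/2\qquad\text{and}\qquad|D\hat v(\Ga_0)e|\ge2\gamma .
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{p.prep}}
Let $c_*$ be a non-real root of $c^3+2c^2+2c+2$. The critical orbit of $Q=Q_{c_*}$ is $0\mapsto c_*\mapsto-\alpha\mapsto\alpha$, where $\alpha$ is a repelling fixed point. Since $c_*=\alpha-\alpha^2$, the number $\nu_*=1/(2\alpha)$ is not real. Let $\xi$ be a coordinate at $\alpha$ in which the local inverse of $Q$ is $\psi_0(\xi)=\nu_*\xi$.

\smallskip\noindent\emph{The Markov system.}
The points $0$ and $-c_*$ are not postcritical, and their preimages accumulate on $\alpha$. Hence there is a branch $\chi$ taking $0$ to a point near $\alpha$. There is also a branch $\psi$ along a backward orbit $\alpha,-\alpha,-c_*,\dots$ that returns near $\alpha$. In the coordinate $\xi$ we have $\psi(0)\psi'(0)\ne0$.

We can also assume that $\psi''(0)\neq0$. Otherwise replace $\psi$ by $\chi\circ Q^{-3}\circ\psi_0^m\circ\psi$ with $m$ large, where $Q^{-3}$ takes values near the critical point. Up to an affine map this tends to $\sqrt\psi$, whose second derivative at $0$ is not zero.

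Put $\psi_1=\psi_0^m\circ\psi$ and $V=\{|\xi|<|\nu_*|^{m-1/2}|\psi(0)|\}$. For large $m$, $\{\psi_0,\psi_1\}$ is a Markov system. Composing $\chi$ with a power of $\psi_0$, we get $\chi(0)\in V\setminus\{\alpha\}$.

\smallskip\noindent\emph{The tangency.}
Let $c=c_n(\la)$ be near $c_*$. The graph $T_\chi\Ga_0\subset W^u(P')$ lies over a disc around $x=0$. By \eqref{e.cross}, the intersections of its third iterate with $W^s_{\rm loc}(P')$ are the zeros of a function $Q_c^3(x)-\alpha(c)+o(1)$. This function has a single critical point near $0$, which is simple, with critical value $Q_c^3(0)-\alpha(c)+o(1)$. The limit of this value has an isolated zero at $c_*$. As $c_n$ is proper, Rouch\'e's theorem gives parameters with $c_n\to c_*$ and a quadratic non-persistent tangency of $P'$. We let $\la_1$ be one of them, with $n$ large. Proposition~\ref{p.link} relates $\Lambda'$ to $P$.

\smallskip\noindent\emph{Nonlinearity.}
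Vary a horizontal graph by $\delta\Ga$, keeping $(x',z')$ fixed. By \eqref{e.cross}, $2x\,\delta x=-b\,\ell(\delta\Ga(x,0))$ and $\delta y'=\bv\,\delta x$, up to $o(b)\|\delta\Ga\|$. Hence, for a branch $\psi$ of $Q^{-k}$, uniformly on $\cG$ and in operator norm,
\[
(-b)^{-k}DT_\psi\to\mathsf L_\psi,\qquad(\mathsf L_\psi\delta\Ga)(x,z)=\psi'(x)\,\ell\big(\delta\Ga(\psi(x),0)\big)\,\bv.
\]
Thus $\mathsf L_\psi$ pulls back the form $\ell(\delta\Ga(x,0))\,dx=\sum_j l_j(\delta\Ga)\,\xi^jd\xi$. The compact operator $\mathsf L_{\psi_0}$ has the simple eigenvalues $\nu_*^{j+1}$, with eigenfunctionals $l_j$, and no other nonzero eigenvalue.

So the two largest eigenvalues of $DT_0(\Ga_0)$ are simple. They are $\mu_0=-b(\nu_*+o(1))$ and $\mu_0\nu$, with $\nu=\nu_*+o(1)$ not real. Let $e$ and $e_1$ be eigenvectors with $l_0(e)=l_1(e_1)=1$. The nonlinear part of $T_0$ is $o(b)\|\Ga-\Ga_0\|^2$, and $\|T_0^j\Ga-\Ga_0\|\le C|Cb|^j$. Variation of constants therefore gives, as $m\to\infty$,
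\[
T_0^m\Ga=\Ga_0+\mu_0^m\Phi(\Ga)e+(\mu_0\nu)^m\Phi_1(\Ga)e_1+o(|\mu_0\nu|^m).
\]
It also shows that $\Phi(\Ga)-l_0(\Ga-\Ga_0)$ and $\Phi_1(\Ga)-l_1(\Ga-\Ga_0)$ tend to $0$ uniformly as $n\to\infty$. This proves (N1).

At $(\alpha,0)$ the graphs $\Ga_0$ and $T_1\Ga_0$ tend to $\alpha\bv$ and $-\alpha\bv$. Moreover $(-b)^{-k}\kappa(1)\to\psi_1'(0)$, where $k$ is the length of $\psi_1$. This proves (N2). Substituting the expansion in $\Phi\circ T_1\circ T_0^m\circ T_1$ gives (N3), with
\[
\beta=\frac{D(\Phi\circ T_1)(\Ga_0)e_1\cdot D(\Phi_1\circ T_1)(\Ga_0)e}{\kappa(1)^2}\ \longrightarrow\ \frac{\psi_1(0)\,\psi_1''(0)}{\psi_1'(0)}\ne0 .
\]

\smallskip\noindent\emph{Multipliers and condition {\rm(S2)}.}
Compare (N1) with \eqref{e.incl} for the saddle $P'$. It follows that $\mu_0$ is the central stable multiplier of $P'$, and that $\Phi(\Ga)$ is a nonzero multiple of $\phi^s(\Ga\cap W^s_{\rm loc}(P'))$. The tangency enters $W^s_{\rm loc}(P')$ with $y\to-\alpha\bv$. Evaluating $\Phi$ on the constant graph $y$ shows that $\phi^s\ne0$ there.

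On $\Ga_0$ the map $R_n^{-1}$ tends to $(x,z)\mapsto(\psi_0(x),0)$. So $\sigma_0\to2\alpha$, and the function $\phi^u$ of $P'$, suitably normalized, tends to $\xi$. Since $\xi(\chi(0))\neq0$, condition (S2) holds. Finally, $\mu_0\sigma_0^2=O(b)\to0$. \qed

\subsection{Proof of Proposition~\ref{p.net}}
Constants $C$ depend only on the pair and on $\cL$. We call a holomorphic function $g$ on $\cG$ \emph{$(\kappa,\delta)$-linear} if $\kappa\neq0$ and $\|g-g(\Ga_0)-\kappa\Phi\|\le\delta|\kappa|$. By (N1) and Cauchy's estimates, every bounded holomorphic $g$ satisfies
\begin{equation}\label{e.lin}
\big\|g\circ T_0^k-g(\Ga_0)-\mu_0^k\,(Dg(\Ga_0)e)\,\Phi\big\|\le C\,\|g-g(\Ga_0)\|\,|\mu_0\theta|^k .
\end{equation}
Applying this to $g\circ T_w$ gives the following rule.
\begin{enumerate}
\item[$(*)$] Let $g$ be $(\kappa,\delta)$-linear with $\delta\le1$, and let $w$ be any word. Then $\kappa'=D(g\circ T_w)(\Ga_0)e/\kappa$ satisfies $|\kappa'-\kappa(w)|\le C\delta$. If $\kappa'\ne0$, then $g\circ T_{w0^k}$ is $(\kappa\kappa'\mu_0^k,\,C\theta^k/|\kappa'|)$-linear.
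\end{enumerate}
Put $\ve=N|\rho|$, $H=\exp((\log N)^{1/3})$ and $m=\lceil30\log\log N\rceil$.

\smallskip\noindent\emph{Step 1: a separated set of leaves.}
Note that $\kappa(0)=\mu_0$ and $\kappa(1)$ are not zero. Fix a small $\delta_0$ and then a large $k_0$, and consider the two blocks $00^{k_0}$ and $10^{k_0}$. By $(*)$, composition with either block takes a $(\kappa,\delta_0)$-linear function to a $(\tilde\kappa,\delta_0)$-linear one with $|\tilde\kappa|\ge|\kappa|/C$. By (N2), the ranges of the two compositions are at distance at least $|\kappa|/C$.

Start from $\Phi$, and let $p$ run over the $2^m$ words made of $m$ blocks. Then the points $z_p=\Phi(T_p\Ga_0)$ are $C^{-m}$-separated, and $|\kappa(p)|\ge C^{-m}$.

\smallskip\noindent\emph{Step 2: a good scale.}
We claim that there is $\zeta$ with $H<|\zeta|<2H$ such that the points $\zeta z_p$ are $\ve/8$-dense in $\CC/L$.

Choose $\zeta/H$ at random in the annulus $1<|x|<2$, with a fixed smooth density. For a nontrivial character $\chi$ of $\CC/L$, let $S_\chi$ be the mean of the numbers $\chi(\zeta z_p)$. Expanding the square and integrating by parts gives
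\[
\mathbb E|S_\chi|^2\le2^{-m}+C^m/H .
\]
Let $\varphi$ be the self-convolution of the probability density of a disc of radius $\ve/16$ centered at $0$ in $\CC/L$. Its Fourier coefficients are nonnegative, and their sum is $\varphi(0)\le C\ve^{-2}\le C(\log N)^6$. Hence the expectation of $\sum_{\chi\ne1}\hat\varphi(\chi)|S_\chi|$ tends to $0$. Choose $\zeta$ for which this sum is less than one. Then $\sum_p\varphi(x-\zeta z_p)>0$ for every $x$, which proves the claim.

\smallskip\noindent\emph{Step 3: realizing the scale.}
Put $\delta=H^{-2}$. We find a word $w_1$ of length $O(\log N)$ such that $Nv\circ T_{w_1}$ is $(\zeta(1+O(\delta)),\delta)$-linear.

For large $i$ write $\kappa(10^i1)=\mu_0^i\kappa(1)^2\exp(a_i)$, where $a_i\sim\beta\nu^i$. Since $\nu$ is not real, every sufficiently long string of consecutive $a_i$ contains one that makes an angle of at most $65^\circ$ with a given direction. So for $r\neq0$ in a fixed bounded set there is such an $a_i$, for the direction of $r$, with $|r|/C\le|a_i|\le|r|/4$. Then $|r-a_i|\le(1-1/C')|r|$.

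Repeat this until the remainder is below $\delta/2$, and then add negligible terms $a_i$. We obtain an integer $J=O(\log H)$ such that every $r$ in the bounded set is within $\delta$ of a sum $a_{i_1}+\dots+a_{i_J}$ of exactly $J$ terms, with all indices $O(\log H)$.

Let $B=Dv(\Ga_0)e$, so that $\gamma\le|B|\le C$. Choose an integer $n_0$ and a bounded $r$ with
\[
NB\,\kappa(1)^{2J}\mu_0^{n_0}\exp(r)=\zeta .
\]
Then $n_0\asymp\log N$. Take the indices $i_1,\dots,i_J$ for this $r$, and put
\[
w_1=0^k\,(10^{i_1}1)\,0^k\cdots(10^{i_J}1)\,0^{k+l},\qquad l=n_0-(J+1)k-\textstyle\sum_j i_j,
\]
where $k$ is a large constant times $\log H$. We have $l\ge0$, because $(\log H)^2=o(\log N)$.

Apply \eqref{e.lin} once and $(*)$ $J$ times. Each $|\kappa(10^{i_j}1)|$ is at least $H^{-C}$. So at every step both the defect of linearity and the relative error in the coefficient are at most $C\theta^kH^{2C}\le\delta/J$. The final coefficient is $NB\kappa(1)^{2J}\mu_0^{n_0}\exp(\sum a_{i_j})(1+O(\delta))=\zeta(1+O(\delta))$.

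\smallskip\noindent\emph{Step 4: conclusion.}
By Step 3, $Nv\circ T_{w_1}$ equals a constant plus $\zeta\Phi+O(1/H)$. By Step 2 there are $p$ and $\omega\in\omega_0+L/N$ with $N|v(T_{w_1p}\Ga_0)-\omega|\le\ve/4$.

By $(*)$ and Step 1, $Nv\circ T_{w_1p0^j}$ is $(\zeta'\mu_0^j,C^m\theta^j)$-linear, where $HC^{-m}\le|\zeta'|\le CH$. Take the least $j$ with $|\zeta'\mu_0^j|\,\|\Phi\|\le\ve/8$. Then $j\asymp\log H$, so $C^m\theta^j\to0$. For $w=w_1p0^j$ we get
\[
\|\hat v\|\le\tfrac14+\tfrac18+o(1),\qquad|D\hat v(\Ga_0)e|\ge4\gamma\,(1-o(1)).
\]
The length of $w$ is at most $C\log N$, so only finitely many words are needed. \qed

\section{Lattices generated by a saddle-node}\label{s.lattice}

\begin{proposition}\label{p.lattice}
There is a compact family $\cL$ of lattices with the following property. For every large $N$ there are $c\in\DD$ outside the Mandelbrot set, a univalent map $\iota\colon\DD_5\to\DD_3$, a lattice $L\in\cL$, and numbers $\omega_0$ and $\rho$ with $N|\rho|\asymp(\log N)^{-2}$, such that $Q_c$ has the following branches over $V=\iota(\DD_4)$.
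\begin{enumerate}
\item For each $\omega\in(\omega_0+L/N)\cap\DD_2$, a branch $\psi_\omega$ with
\[
\iota^{-1}\psi_\omega\iota(\xi)=\omega+\rho\,(\xi+\epsilon_\omega(\xi)),\qquad|\epsilon_\omega|,|\epsilon_\omega'|<1/10\ \text{ on }\DD_4 .
\]
\item A branch $\psi_*$ with $c\in\psi_*\iota(\DD_{1/4})$ and $\operatorname{diam}\psi_*(V)<1$.
\end{enumerate}
\end{proposition}

Since $\rho=o(1/N)$, the branches $\psi_\omega$ form a Markov system.

\subsection{Parabolic implosion}
We use two known facts, for which we refer to \cite{La,Do,S1,S2} and to the exposition in \cite[Section 1]{Ch}.

\smallskip\noindent{\bf(P1)} Let $g(z)=z+a_2z^2+\cdots$ with $a_2\ne0$. There are an attracting Fatou coordinate $\cA$, defined on the parabolic basin, and a repelling parametrization $\cR$, extended as far as iteration allows. They satisfy $\cA\circ g=\cA+1$ and $\cR(W+1)=g(\cR(W))$. As $W\to\infty$ in a sector avoiding $\RR_+$, we have $\cR(W)\sim-1/(a_2W)$ and $\cR'(W)\sim1/(a_2W^2)$. For large $|\im W|$ the point $\cR(W)$ lies in the immediate basin. The horn map $E=\cA\circ\cR$ commutes with $W\mapsto W+1$, and we normalize $\cR$ so that $E(W)-W\to0$ as $\im W\to+\infty$.

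Lavaurs' theorem says that for every $\tau\in\CC$ there are $\vartheta_j\to0$ and $k_j\to\infty$ such that, for every $k\in\ZZ$,
\[
(e^{2\pi i\vartheta_j}g)^{k_j+k}\to\cR(\cA+\tau+k)
\]
locally uniformly where the limit is defined. These limits are the \emph{Lavaurs maps of phase $\tau$}.

\smallskip\noindent{\bf(P2)} Let $\cA_1,\cR_1,E_1$ be these maps for $g_1(z)=z+z^2$. Define $h$ by $h(e^{2\pi iw})=e^{2\pi iE_1(w)}$ and $h(0)=0$, and restrict it to the component $U\ni0$ of its domain. Then $U$ is bounded, $h'(0)=1$ and $h''(0)\neq0$. On its immediate parabolic basin $B$, the map $h$ is conformally conjugate to $g_1$ on its basin. Its critical value is $\zeta_0=e^{2\pi i\cA_1(-1/4)}$. In particular $B$ is simply connected.

\smallskip
Let $\cA_2\colon B\to\CC$, $\cR_2$ and $E_2$ be the maps of $h$, with $\cA_2(\zeta_0)=0$. We say that $W$ is an \emph{exit point} if $\cR_2(W+k)\in\partial U$ for some $k\in\ZZ$. We denote by $\Xi$ any local determination of
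\[
\Xi(W)=\cR_1\Big(\frac1{2\pi i}\log\cR_2(W+k)\Big),\qquad k\in\ZZ .
\]
At an exit point, some determination takes a value in the Julia set of $g_1$. This set is perfect, it contains no critical point, and the preimages of $0$ are dense in it. Also $g_1\circ\Xi$ is again a determination. Hence \emph{every exit point is accumulated by simple zeros of determinations of $\Xi$}.

\begin{lemma}\label{l.exit}
\begin{enumerate}
\item A connected open set $O$ that meets $\cR_2^{-1}(B)$ and contains no exit point is contained in $\cR_2^{-1}(B)$.
\item There is an exit point with negative imaginary part.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We can assume that $O$ is bounded. Then $\cR_2(O+k)\subset U$ for very negative $k$. By induction this holds for all $k$, since each of these sets is connected, meets $U$ and avoids $\partial U$. By Vitali's theorem $\cR_2(\cdot+k)\to0$ on $O$ as $k\to+\infty$. So $\cR_2(O)$ lies in the basin, and hence in $B$.

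(2) The function $\cA_2$ is real on the postcritical set. So its inverse, defined in the attracting petal, extends to the upper half-plane $\HH$ by pulling back. For large $\im W$ it equals $\cR_2\circ\Theta$, where $\Theta(W)=E_2^{-1}(W)=W+o(1)$. By Vitali's theorem the backward orbits $\cA_2^{-1}(W-k)$ tend to $0$ for all $W\in\HH$, so they enter the repelling petal. Thus $\Theta$ extends to $\HH$, commutes with $W\mapsto W+1$, and takes values in $\cR_2^{-1}(B)$.

Suppose that $-\HH$ contains no exit point. By (1), $-\HH\subset\cR_2^{-1}(B)$. If $\Theta(\HH)$ met $-\HH$, their union would contain a path from very large to very negative imaginary part, together with all its integer translates. The image under $\cR_2$ of a translate far to the left crosses the repelling petal. Closing it through the attracting petal gives a loop in $B$ around $0\notin B$, which is impossible.

So $\Theta(\HH)\subset\HH$. In the coordinate $e^{2\pi iW}$, the Schwarz lemma gives $\Theta=\mathrm{id}$. Hence $\cR_2(\CC\setminus\RR)\subset B$. Each point of $\partial U$ is accumulated by points outside $\overline U$, namely those that correspond to escaping points of $g_1$. As $\cR_2$ is open, there is no real exit point either. By (1), $\cR_2$ is then entire and bounded, a contradiction.
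\end{proof}

\subsection{Proof of Proposition~\ref{p.lattice}}
By Lemma~\ref{l.exit}, some determination $\Xi_*$ has a simple zero $\tau_0$ with $\im\tau_0<0$. Let $\tau$ vary in a small closed disc around $\tau_0$, and let $\cL$ be the family of lattices $\ZZ+\tau\ZZ$.

\smallskip\noindent\emph{A lattice coordinate and a homoclinic return.}
In the coordinate $e^{2\pi iW}$, the map $E_2+\tau$ has a repelling fixed point at $0$. Linearizing it gives a map $\cK_\tau(u)=u+o(1)$ on an upper half-plane, holomorphic in $\tau$, with
\begin{equation}\label{e.K}
\cK_\tau(u+1)=\cK_\tau(u)+1,\qquad\cK_\tau(u+\tau)=E_2(\cK_\tau(u))+\tau .
\end{equation}
As long as the range of $\cK_{\tau_0}$ contains no exit point, Lemma~\ref{l.exit}(1) and \eqref{e.K} extend it further down by $|\im\tau_0|$. This process stops, since otherwise $\cR_2\circ\cK_{\tau_0}$ would be entire and bounded. So for some determination $\Xi_0$, the function $\Xi_0\circ\cK_{\tau_0}$ has a simple zero. For $\tau$ near $\tau_0$, let $\chi_\tau$ be the corresponding inverse of $\Xi_0\circ\cK_\tau$. It is defined near a fixed closed disc $D$ around $0$.

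\smallskip\noindent\emph{The chart and the branches.}
For $|\xi|<5$ put $\iota_\tau(\xi)=\Xi\circ\cK_\tau(N(100i+\xi))$, taking $k=0$ and a logarithm with bounded imaginary part. By the asymptotics in (P1), $\iota_\tau\to0$ and
\[
\iota_\tau'(\xi)=\frac{-2\pi i+o(1)}{(100i+\xi)\log^2N}
\]
uniformly. In particular $\iota_\tau$ is univalent for large $N$. For $l\in\ZZ+\tau\ZZ$ within $3N$ of $100iN$, define on $D$
\[
\psi_l=\Xi\circ\cK_\tau\circ(\chi_\tau+l).
\]
Then
\[
\iota_\tau^{-1}\psi_l\iota_\tau(\xi)=\frac{\chi_\tau(\iota_\tau(\xi))+l}N-100i=\omega_0+\frac lN+\rho\Big(100i\log\Big(1+\frac\xi{100i}\Big)+o(1)\Big),
\]
where $\omega_0=\chi_\tau(\iota_\tau(0))/N-100i$ and $\rho=\chi_\tau'(0)\iota_\tau'(0)/N$. This has the form required in (1).

\smallskip\noindent\emph{The critical value.}
Near the critical value $-1/4$ of $g_1$, put
\[
g_*(z)=\Xi_*\big(\cA_2(e^{2\pi i\cA_1(z)})+\tau\big).
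\]
Fatou coordinates are not critical at these critical values. So $g_*$ has an inverse $\psi_*$ on a fixed neighborhood of $0$, and $g_*(-1/4)=\Xi_*(\tau)$.

We now choose $\tau$. By Rouch\'e's theorem there is $\tau'$, tending to $\tau_0$, with $\Xi_*(\tau')=\iota_{\tau'}(0)$. Fix a positive real number $z_0$ in the interior of $D$; it escapes to infinity under $g_1$. Choose integers $m_1,m_2$ with $m_1-m_2\tau'=100iN+O(1)$. The function $\tau\mapsto\psi_{m_1-m_2\tau}(z_0)$ has derivative $O(\log^{-2}N)$ near $\tau_0$, and it differs from $\Xi_*$ by $o(1/N)$ at $\tau'$. Since $\Xi_*'(\tau_0)\neq0$, the two functions agree at some $\tau=\tau'+o(1/N)$. We fix this $\tau$. Then $g_*(-1/4)\in\iota_\tau(\DD_{1/8})$, and some $\psi_l^{-1}$ takes this point to $z_0$.

\smallskip\noindent\emph{Approximation by polynomials.}
Each $l$ above has the form $m_1-m_2\tau$ with $m_2>0$. By \eqref{e.K}, the map $\psi_l^{-1}$, read in the plane of $h$, is a composition of $m_2$ Lavaurs maps of $h$ of phase $\tau$. Similarly, $g_*$ involves one such map. By (P1), these finitely many maps are approximated by iterates of a single map $e^{2\pi i\vartheta}h$, with $\vartheta$ small.

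Under $w\mapsto e^{2\pi iw}$ and $\cR_1$, the map $e^{2\pi i\vartheta}h$ corresponds to the Lavaurs maps of $g_1$ of phase $\vartheta$. A change of logarithm only changes the integer $k$ in (P1). For $g_*$ we begin with one more Lavaurs map of $g_1$, which takes $z$ to the point with coordinate $e^{2\pi i(\cA_1(z)+\vartheta)}$.

Apply (P1) again, now to $g_1$. The maps $\psi_l^{-1}$ and $g_*$ are then approximated, as closely as we wish, by iterates of a single polynomial $e^{2\pi i\vartheta'}g_1$. Its critical orbit passes near $z_0$, so it escapes. An affine map close to $z\mapsto z+1/2$ conjugates this polynomial to some $Q_c$ with $c$ near $1/4$. Conditions (1) and (2) are open, so they hold for $Q_c$ in the transported chart. \qed

\section{Stabilization of tangencies. Proof of Theorem~\ref{t.main}}\label{s.stab}

By Propositions~\ref{p.quadratic} and \ref{p.prep}, we have a parameter $\la_1$ near $\la_0$, a nonlinear pair with horseshoe $\Lambda'$, and a tangency of $P'\in\Lambda'$. Fix $N$ so large that Propositions~\ref{p.net} and \ref{p.lattice} both apply, and take the objects they provide.

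We now apply Section~\ref{s.simple} to the tangency of $P'$. From here on $G$, $R_n$, $a$, $b$, $c_n$ and $(x,z,y)$ refer to this tangency. Choose parameters $\hat\la_n\to\la_1$ with $c_n(\hat\la_n)=c$. Let $\Lambda''$ be the horseshoe of the system $\{\psi_\omega\}$. By Proposition~\ref{p.link} it is homoclinically related to $P'$. So $P$, $\Lambda'$ and $\Lambda''$ lie in a single basic set. It remains to find a robust tangency between $W^u(\Lambda')$ and $W^s(\Lambda'')$.

\subsection{Folds}
Let $\xi$ be either of the coordinates $x$ and $\iota^{-1}(x)$. A \emph{fold} is an embedded disc
\[
(\xi,z,y)=\big(\mathsf v(z)+r^2,\ z,\ y(r,z)\big),\qquad(r,z)\in\DD\times\BB^u,
\]
with $|\mathsf v|<2$ and $y\in\BB^s$. Its \emph{vertex} is $\mathsf v(0)$. At $(r,z)=(0,0)$ the fold is tangent to the constant vertical graph $(\mathsf v(0),0)$.

Let $\hat\psi$ denote $\psi_*\iota$ or one of the maps $\iota^{-1}\psi_\omega\iota$. It is univalent on $\DD_4$, and its range has diameter less than one.

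\begin{lemma}\label{l.fold}
Suppose that the vertex of a fold lies in $\hat\psi(\DD_{3/4})$. For large $n$, the iterate of the fold along this branch contains a fold in the coordinate $\iota^{-1}(x)$, with vertex $\hat\psi^{-1}(\mathsf v(0))+o(1)$. The error is uniform over all folds, and holomorphic families of folds over $\cG$ go to holomorphic families.
\end{lemma}

\begin{proof}
Restrict to those $r$ with $\mathsf v(0)+r^2\in\hat\psi(\DD_{3.5})$. Given $r$ and the final coordinate $z'$, \eqref{e.cross} determines a unique $z=o(1)$. By Cauchy's estimate $\mathsf v(z)=\mathsf v(0)+o(1)$. Therefore
\[
\xi'=\hat\psi^{-1}(\mathsf v(0)+r^2)+o(1).
\]
For each $z'$ this is a double covering of $\DD_3$, branched over a single value $\mathsf v'(z')=\hat\psi^{-1}(\mathsf v(0))+o(1)$. Take $r'=\sqrt{\xi'-\mathsf v'(z')}$ as the new parameter.
\end{proof}

The first family of folds is obtained as follows. For $\Ga\in\cG$, by \eqref{e.incl} the graph $T_0^j\Ga$ is given near the point $q^-$ of $P'$ by $\mu_0^j(k\Phi(\Ga)e^s+o(1))$, with $k\neq0$. Take $j$ with $|\mu_0^j|\asymp|a|^2$. Since $|\mu_0\sigma_0^2|<1$, we have $ab=o(a^2)$. By Remark~\ref{r.subst} and \eqref{e.nonzero}, $G(T_0^j\Ga)$ contains the disc parametrized by $(x,z')$ with
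\begin{equation}\label{e.first}
x'=x^2+c+d\,\Phi(\Ga)+o(1),\qquad y'=x\bv+o(1),
\end{equation}
where $d$ is a fixed nonzero multiple of $\mu_0^j/a^2$. This disc contains a fold $F(\Ga)$ with vertex $c+d\,\Phi(\Ga)+o(1)$.

Let $g=(\psi_*\iota)^{-1}$, so that $|g(c)|<1/4$. Choose the least $j$ with $|g'(c)\,d|\,\|\Phi\|\le1/8$. By Koebe's theorems $g(c+d\,\Phi)$ is well defined and bounded by $1/2$. Its derivative at $\Ga_0$ along $e$ has modulus at least $4\gamma-o(1)$. Applying Lemma~\ref{l.fold} with the branch $\psi_*$, we get a holomorphic family of folds $F_0(\Ga)$ whose vertex function $v_0$ belongs to $\cV$.

\subsection{Proof of (A)}
Suppose that we have a family of folds $F_m(\Ga)$ with vertex function $v_m\in\cV$. Proposition~\ref{p.net} gives a word $w=w_{m+1}$ and a point $\omega=\omega_{m+1}$, which necessarily lies in $\DD_2$. By Proposition~\ref{p.lattice}(1), the function $\hat\psi_\omega^{-1}\circ v_m\circ T_w$ is bounded by $0.6$, and its derivative at $\Ga_0$ along $e$ has modulus at least $1.8\gamma$.

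Here $T_w$ is the transform for $f_{\la_1}$. The functions in $\cV$ are uniformly Lipschitz on $\frac23\cG$, there are finitely many words, and $\rho$ is fixed. So replacing $T_w$ by the transform for $f_{\hat\la_n}$ causes an error $o(1)$ that does not depend on $v_m$.

Let $F_{m+1}(\Ga)$ be the fold obtained from $F_m(T_w\Ga)$ by Lemma~\ref{l.fold} with the branch $\psi_\omega$. Its vertex function differs from the function above by a uniform $o(1)$. By Cauchy's estimate it belongs to $\cV$ once $n$ exceeds a bound that does not depend on $m$. So the construction continues for all $m$.

Let $\Ga_\infty=\lim T_{w_1\cdots w_m}\Ga_0$, which is an unstable leaf of $\Lambda'$. For each $m$ we have $\Ga_\infty=T_{w_1\cdots w_m}\Ga^{(m)}$ for some $\Ga^{(m)}\in\cG$. The fold $F_m(\Ga^{(m)})$ is tangent to a constant vertical graph $\Si_m$. Pulling back, $F(\Ga_\infty)$ is tangent to
\[
S_{\psi_*}S_{\psi_{\omega_1}}\cdots S_{\psi_{\omega_m}}\Si_m .
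\]
These graphs converge to a disc $\Si_\infty$ in a stable leaf of $\Lambda''$. The points of tangency stay in a compact part of the fold and of $\BB^s$. Hence $F(\Ga_\infty)\subset W^u(\Lambda')$ is tangent to $\Si_\infty$.

Fix a large $n$. We have used only that finitely many iterates of $f_{\hat\la_n}$ are uniformly close to their models on fixed compact sets. So the same construction works for every holomorphic map near $f_{\hat\la_n}$. This proves (A), with $\cN$ a small neighborhood of $\hat\la_n$. \qed

\subsection{Proof of (B)}
Take a small disc $D$ around $c$, disjoint from the Mandelbrot set, on which the branches of Proposition~\ref{p.lattice} persist. Let $D_n$ be the component of $c_n^{-1}(D)$ that contains $\hat\la_n$. Then $c_n(D_n)=D$, and we can assume that $\cN\subset D_n$.

Fix any itineraries for $\Ga_\infty$ and $\Si_\infty$, and continue these leaves over $D_n$. By \eqref{e.first}, $F(\Ga_\infty)$ and $\Si_\infty$ are tangent, and then quadratically, exactly at the zeros of a holomorphic function
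\[
\Delta(\la)=c_n(\la)+d\,\Phi(\Ga_\infty)-x_\infty(c_n(\la))+o(1).
\]
Here $x_\infty(c')$ is the point of the Julia set of $Q_{c'}$ with the itinerary of $\Si_\infty$, and the error is uniform in the itineraries. Since $D_n$ is exponentially small and $j=O(n)$, the term $d\,\Phi(\Ga_\infty)$ is constant on $D_n$ up to $o(1)$.

We claim that for large $n$ none of these functions vanishes identically. Otherwise, by compactness of the space of itineraries, some function $x_\infty(c')-c'$ would equal a constant $d_0$ on $D$. The complement of the Mandelbrot set is connected, and the Julia set moves holomorphically along its paths. So $c'+d_0$ would belong to the Julia set of $Q_{c'}$ for all large $c'$. This is false, because that set lies in $\{|x|\le2\sqrt{|c'|}\}$.

Thus each $\la\in\cN$ is an isolated zero of some $\Delta$. By the inclination lemma, the two leaves are limits, uniformly near $\la$, of iterates of the discs of $W^u(P)$ and $W^s(P)$ found in Proposition~\ref{p.link}. By Hurwitz's theorem, $\la$ is a limit of parameters with quadratic non-persistent tangencies of $P$. Their orbits leave $W^u_{\rm loc}(P)$ and enter $W^s_{\rm loc}(P)$ near the tangency of Proposition~\ref{p.quadratic}. So they satisfy (S2), and they are simple. \qed

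\section{Proof of Theorem~\ref{t.surface} and Corollary~\ref{c.sinks}}\label{s.end}

\subsection{Proof of Theorem~\ref{t.surface}}
On a surface the bundles $E^{ss}$ and $E^{uu}$ are zero, and the strong manifolds reduce to the orbit of $P$. So every tangency is simple, and Theorem~\ref{t.main}(A) applies. \qed

\subsection{Proof of Corollary~\ref{c.sinks}}
Take a tangency given by Theorem~\ref{t.main}(B), and apply Lemma~\ref{l.return} to it with $c=0$. By \eqref{e.cross}, for large $n$ the map $R_n$ has a hyperbolic fixed point near the origin, with $s+1$ contracting directions and $u-1$ expanding ones. Its period under $f_\la$ tends to infinity with $n$.

Hence, for each $m$, the parameters with a hyperbolic periodic orbit of stable dimension $s+1$ and period greater than $m$ form an open and dense subset of $\cN$. The intersection of these sets is the required residual set. \qed

\end{document}
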